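\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{qtn}{Question}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\X}{\mathfrak X}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BE}{\mathbb E}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sR}{\mathsf R}
\newcommand{\md}{/\!\!/}
\newcommand{\Mor}{\operatorname{\mathsf{Mor}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rk}{\operatorname{rk}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{A Chevalley--Shephard--Todd theorem for connected groups}
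\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group and $V$ a self-dual $G$-module. Call an element of $G$ a reflection if it fixes a point of a closed orbit lying over a stratum of codimension at most one in $V\md G$. We prove that the subgroup generated by the reflections has a polynomial algebra of invariants. If $V$ is orthogonal, then $\BC[V]^G$ is polynomial if and only if $G$ is generated by reflections. This covers all real representations of compact connected Lie groups. Both results follow from a necessary and sufficient condition for polynomiality, which holds for every self-dual module and involves the lattice points of a zonotope built from the weights of $V$. No classification is used.
\end{abstract}
\maketitle

\section*{Introduction}

\noindent
The ground field is $\BC$. Throughout, $G$ is a connected reductive group with Lie algebra $\g$, and $V$ is a finite-dimensional $G$-module. We say that $V$ is \emph{coregular} if $\BC[V]^G$ is a polynomial algebra.

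Dixmier described the vector fields on $\g$ that kill the invariants \cite{Di}, and Levasseur and Stafford described the differential operators that commute with them \cite{LS}. Panyushev extended both results to other modules \cite{Pa}. Coregularity is the first hypothesis of his main theorems \cite[Theorems 4.2 and 4.9]{Pa}, as it is of many results modelled on the adjoint representation. For a finite group, the theorem of Chevalley, Shephard and Todd \cite{Ch,ST} says that this hypothesis holds exactly when the group is generated by reflections. Our aim is to prove such a criterion for connected groups.

So far, coregular modules have been listed for simple groups \cite{KPV,S78,AG} and, among irreducible modules, for semisimple groups \cite{Li}. There are criteria for tori \cite{We} and quivers \cite{Bo}, and uniform proofs for special classes such as polar representations \cite{DK}. The lists show regularities that were found by inspection. For instance, an irreducible module of a simple group is coregular whenever its generic stabiliser is not central, see \cite[\S\,8]{PV}. Edidin, Satriano and Whitehead proposed an analogue of the Chevalley--Shephard--Todd theorem for irreducible modules, in terms of the locus of non-stable points, and verified it for simple groups \cite{ESW}. Gorodski, Kollross and Wilking classified the representations of compact simple groups whose orbit space has a boundary \cite{GKW}. We know of no earlier criterion that applies to all orthogonal modules of all connected reductive groups.

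Recall that $V\md G$ is stratified by the conjugacy classes of the stabilisers of closed orbits.

\begin{df}
Let $v\in V$ have a closed orbit. Its stabiliser $G_v$ is a \emph{reflection subgroup} if the corresponding stratum has codimension at most one in $V\md G$. The elements of such subgroups are \emph{reflections}, and $G_r$ is the normal subgroup that they generate.
\end{df}

\noindent
For a finite linear group, the same definition gives the usual pseudo-reflections and the identity.

\begin{thm}\label{thm:A}
Let $V$ be a self-dual $G$-module.
\begin{itemize}
\item[\sf (i)] $\BC[V]^{G_r}$ is a polynomial algebra. The affine space $V\md G_r$ is a self-dual $G/G_r$-module, and the identity is its only reflection.
\item[\sf (ii)] If $V$ is orthogonal, then $V$ is coregular if and only if $G$ is generated by reflections.
\end{itemize}
\end{thm}

The proof goes through a second criterion, which also covers symplectic modules. Let $\pm\beta_1,\dots,\pm\beta_m$ be the non-zero weights of $V$, with multiplicities, and let $\rho$ be the half-sum of the positive roots. Put
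\[
 \sZ=\{a_1\beta_1+\dots+a_m\beta_m \mid |a_i|\le 1/2\}.
\]
Distances are measured by any rational scalar product invariant under the Weyl group.

\begin{df}
A dominant weight $\chi$ is \emph{inner} if $\dist(\chi+\rho,\sZ)\le\dist(\rho,\sZ)$.
\end{df}

\noindent
There are finitely many inner weights. If $\rho\in\sZ$, the condition says that $\chi+\rho\in\sZ$.

\begin{thm}\label{thm:B}
A self-dual module $V$ is coregular if and only if no simple $G$-module whose highest weight is inner and non-zero occurs in $\BC[V]$.
\end{thm}

The closest earlier work is that of \v Spenko and Van den Bergh on non-commutative resolutions \cite{SV1,SV2}. The zonotope $\sZ$ and the complexes of Section~\ref{sect:cov} are theirs, and for $\rho\in\sZ$ the ``if'' part of Theorem~\ref{thm:B} can be extracted from their results. Proposition~\ref{prop:recip} is a case of Stanley's reciprocity \cite{St}. The function $\eta$ used below is the width of a window in \cite{HLS}, and it also appears in \cite{BK}. The new steps are the ``only if'' part of Theorem~\ref{thm:B} and the proof that reflections act trivially on every inner simple module occurring in $\BC[V]$.

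Section~\ref{sect:prelim} fixes the tools. The two halves of Theorem~\ref{thm:B} are proved in Sections~\ref{sect:cov} and \ref{sect:conv}, and Theorem~\ref{thm:A} in Section~\ref{sect:refl}. Section~\ref{sect:appl} treats compact groups and adjoint vector fields, and gives examples. Section~\ref{sect:open} states what remains open.

\underline{\sl Some notation.} From now on $V$ is self-dual, unless we say otherwise. We write $R=\BC[V]$, $A=R^G$, and $\pi:V\to X=V\md G$ for the quotient morphism. The simple module with highest weight $\chi$ is $\sR(\chi)$. For a $G$-module $U$, the module of covariants $\Mor_G(V,U)=(R\otimes U)^G$ is a finitely generated graded torsion-free $A$-module. Put $M_\chi=\Mor_G(V,\sR(\chi))$. Each graded piece of $R$ is self-dual, so $\sR(\chi)$ occurs in $R$ if and only if $M_\chi\ne0$.

\section{Preliminaries}\label{sect:prelim}

\subsection{}\label{ss:luna}
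Let $v\in V$ have a closed orbit. Then $H=G_v$ is reductive. Choose an $H$-stable complement $N$ to $\g{\cdot}v$ in $V$, and write $N=N^H\oplus N'$ as an $H$-module. The map $x\mapsto v+x$ induces a morphism $N\md H\to X$. By Luna's slice theorem \cite{Lu}, over a neighbourhood of the origin this morphism is \'etale and the pull-back of $V$ along it is $G\times^HN$. Over this neighbourhood the following statements hold.
\begin{itemize}
\item[$\langle1\rangle$] The orbit $H{\cdot}x$ is closed if and only if $G{\cdot}(v+x)$ is closed, and $H_x=G_{v+x}$.
\item[$\langle2\rangle$] The module $\Mor_G(V,U)$ pulls back to $\Mor_H(N,U)$.
\item[$\langle3\rangle$] The stratum of $\pi(v)$ pulls back to $N^H$. Its codimension is therefore $\dim N'\md H$, and the codimension of its preimage in $V$ is that of the null-cone in $N'$.
\end{itemize}
In the representation ring of $H$ we have
\begin{equation}\label{eq:slice}
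 V-\g=N-\h .
\end{equation}
Adjoint modules of reductive groups are self-dual. Hence $N$ and $N'$ are self-dual $H$-modules.

\subsection{}
Fix a maximal torus $T$ with character group $\X$ and Weyl group $W$. Let $w_0$ be the longest element of $W$ and $\X_+$ the set of dominant weights. The scalar product on $\BE=\X\otimes\BR$ identifies $\BE$ with its dual. It gives each rational cocharacter $\lambda$ of $G$ a length $|\lambda|$, which is invariant under conjugation.

Let $s_U(\lambda)$ be the sum of the positive weights of $\lambda$ in a module $U$, and put
\[
 \eta(\lambda)=s_V(\lambda)-s_\g(\lambda).
\]
This function is even and invariant under conjugation. It extends to a piecewise linear function on $\BE$, and
\begin{equation}\label{eq:supp}
 \max_{z\in\sZ}\,(z,\lambda)=(\rho,\lambda)+\tfrac12\eta(\lambda)\qquad\text{for dominant }\lambda .
\end{equation}
In particular, $\eta$ is convex on the dominant chamber.

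For $\chi\in\X_+$, put $d(\chi)=\dist(\chi+\rho,\sZ)$. The polytope $\sZ$ is $W$-stable and $\chi+\rho$ is dominant. So for $c\ge0$ the inequality $d(\chi)\le c$ can be tested on dominant linear forms, and \eqref{eq:supp} gives
\begin{equation}\label{eq:test}
 d(\chi)\le c\ \Longleftrightarrow\
 \text{for every $\lambda$, all weights of $\lambda$ in $\sR(\chi)$ are at most }\tfrac12\eta(\lambda)+c|\lambda| .
\end{equation}

Let $p_\chi$ be the point of $\sZ$ nearest to $\chi+\rho$, and put $u_\chi=\chi+\rho-p_\chi$. The vector $u_\chi$ is rational, $|u_\chi|=d(\chi)$, and $p_\chi$ maximises $(\,\cdot\,,u_\chi)$ on $\sZ$.

\begin{lm}\label{lm:near}
Let $\chi\in\X_+$.
\begin{itemize}
\item[\sf (i)] The vector $u_\chi$ is dominant, and $|u_\chi|^2=(\chi,u_\chi)-\frac12\eta(u_\chi)$.
\item[\sf (ii)] The vector $u_0$ has no central component, and $d(\chi)\ge d(0)$.
\item[\sf (iii)] If $\chi$ is not inner, then $(\chi,u_\chi)>0$.
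\end{itemize}
\end{lm}
\begin{proof}
Write $p=p_\chi$ and $u=u_\chi$.

(i) If $(u,\alpha)<0$ for a positive root $\alpha$, then $(p,\alpha)>0$. This gives $(s_\alpha p,u)>(p,u)$, which is impossible. The formula now follows from \eqref{eq:supp}.

(ii) The isometry $-w_0$ preserves $\sZ$ and $\rho$, so it fixes $u_0$. It acts by $-1$ on the central part of $\BE$, which proves the first claim. It follows that $(\chi,u_0)\ge0$. By \eqref{eq:test} and (i), we get $0\le-|u_0|^2+d(\chi)|u_0|$. Hence $d(\chi)\ge|u_0|=d(0)$.

(iii) Applied to the weight $0$, \eqref{eq:test} gives $-\frac12\eta(u)\le d(0)|u|$. By (i), we have $(\chi,u)\ge|u|\,(d(\chi)-d(0))>0$.
\end{proof}

\subsection{}\label{ss:factor}
Let $G_1$ be a connected closed normal subgroup such that $R^{G_1}$ is polynomial. A $G$-stable graded space of free generators of $R^{G_1}$ identifies $\bar V=V\md G_1$ with a module over $\bar G=G/G_1$. We mark the data attached to $(\bar G,\bar V)$ by a bar. Clearly $\bar V\md\bar G=X$, and a $\bar G$-module has the same covariants on $V$ as on $\bar V$.

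The graded character of $R^{G_1}$ is invariant under inversion on $T$, and it determines the character of the generators. Hence $\bar V$ is self-dual. If $V$ is orthogonal, it has a real form stable under a maximal compact subgroup of $G$. The generators inherit such a real form, so $\bar V$ is orthogonal too.

Suppose that $G{\cdot}v$ is closed, and let $\bar v$ be the image of $v$ in $\bar V$. Then $G_1{\cdot}v$ and $\bar G{\cdot}\bar v$ are closed. Since $G_1{\cdot}v$ is the only closed $G_1$-orbit over $\bar v$, the group $\bar G_{\bar v}$ is the image of $G_v$. Thus each stratum for $\bar G$ is a union of strata for $G$. Consequently, \emph{the reflection subgroups of $\bar G$ are exactly the images of those of $G$}.

\section{Inner weights and modules of covariants}\label{sect:cov}

\noindent
Let $B\supset T$ be the Borel subgroup of the negative roots and $\n$ the Lie algebra of its unipotent radical. For a rational $B$-module $E$, let $H^i(G/B,E)$ denote the cohomology of the associated sheaf. We use the following standard facts, see \cite{Ja}.
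\begin{itemize}
\item For $\mu\in\X$, we have $H^\bullet(G/B,R\otimes\mu)=R\otimes H^\bullet(G/B,\mu)$.
\item (Bott's theorem) If $\mu+\rho$ is singular, then $H^\bullet(G/B,\mu)=0$. Otherwise it is $\sR(\mu^+)$, placed in a single degree, where $\mu^+\in\X_+$ and $\mu^++\rho\in W(\mu+\rho)$. The degree is $0$ if $\mu$ is dominant.
\item The space $H^\bullet(G/B,E)^G$ is the cohomology of the Chevalley--Eilenberg complex $C(E)=(\bigwedge^\bullet\n^*\otimes E)^T$.
\end{itemize}
Note that $C$ is an exact functor from $B$-equivariant $R$-modules to complexes of $A$-modules.

Fix $\chi\in\X_+$ with $u=u_\chi\ne0$. Choose the signs of the $\beta_i$ so that $(\beta_i,u)\ge0$. Put $J=\{i\mid(\beta_i,u)>0\}$, and write $\beta_I=\sum_{i\in I}\beta_i$ for $I\subset J$. Let $V_u$ be the sum of the weight spaces of $V$ on which $u$ is non-positive. It is $B$-stable because $u$ is dominant. Consider the Koszul resolution
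\begin{equation}\label{eq:kosz}
 \dots\to R\otimes{\textstyle\bigwedge^2}(V/V_u)^*\otimes\chi\to R\otimes(V/V_u)^*\otimes\chi\to R\otimes\chi\to\BC[V_u]\otimes\chi\to0 .
\end{equation}
Its $j$-th term has a $B$-stable filtration with quotients $R\otimes(\chi-\beta_I)$, where $I\subset J$ and $\#I=j$.

\begin{lm}\label{lm:closer}
If $\varnothing\ne I\subset J$, then $\dist(\chi+\rho-\beta_I,\sZ)<d(\chi)$.
\end{lm}
\begin{proof}
Write $p_\chi=\sum a_i\beta_i$ with $|a_i|\le\frac12$. Since $p_\chi$ maximises $(\,\cdot\,,u)$, we have $a_i=\frac12$ for $i\in J$. Hence $p'=p_\chi-\beta_I$ lies in $\sZ$, and $\chi+\rho-\beta_I=p'+u$. The point $p'$ does not maximise $(\,\cdot\,,u)$, so it is not the point of $\sZ$ nearest to $p'+u$.
\end{proof}

\begin{thm}\label{thm:suff}
If $M_\chi=0$ for every non-zero inner weight $\chi$, then $V$ is coregular.
\end{thm}
\begin{proof}
We show by induction on $d(\chi)$ that every $M_\chi$ has finite projective dimension over $A$. The induction makes sense because $d$ is bounded only on finite subsets of $\X_+$. If $\chi$ is inner, then $M_\chi$ is $A$ or $0$.

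Suppose that $\chi$ is not inner. Then $(\chi,u)>0$ by Lemma~\ref{lm:near}(iii). All weights of $\bigwedge^\bullet\n^*$ and of $\BC[V_u]$ pair non-negatively with $u$. Therefore $C(\BC[V_u]\otimes\chi)=0$.

Apply $C$ to \eqref{eq:kosz}. It follows that, in the derived category of $A$, the complex $C(R\otimes\chi)$ lies in the triangulated subcategory generated by the complexes $C(R\otimes(\chi-\beta_I))$ with $I\ne\varnothing$. By Bott's theorem, $C(R\otimes\chi)$ is quasi-isomorphic to $M_\chi$. Each of the other complexes is acyclic or quasi-isomorphic to a shift of $M_{\chi'}$, where $\chi'=(\chi-\beta_I)^+$. We have $d(\chi')<d(\chi)$ by Lemma~\ref{lm:closer} and the $W$-invariance of $\sZ$. This completes the induction.

Now take $G$-invariants in the Koszul resolution $R\otimes\bigwedge^\bullet V^*$ of $\BC$. This is a finite resolution of $A/A_+$ by modules of covariants. So $A/A_+$ has finite projective dimension, and the graded algebra $A$ is polynomial.
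\end{proof}

The same complex gives a geometric meaning to $u_0$.

\begin{prop}\label{prop:u0}
Let $G_1$ be a connected closed normal subgroup of $G$ that contains the rational cocharacter $u_0$. Then every closed $G_1$-orbit in $V$ contains a point fixed by $u_0$.
\end{prop}
\begin{proof}
We may assume that $u=u_0\ne0$. Take $\chi=0$ in \eqref{eq:kosz}. By Lemmas~\ref{lm:closer} and \ref{lm:near}(ii), the weight $\rho-\beta_I$ is singular for every $I\neq\varnothing$. Hence the natural map
\[
 R\to H^0(G/B,\BC[V_u])=\BC[G\times^BV_u]
\]
is an isomorphism. The proper morphism $G\times^BV_u\to V$ is thus dominant, and so it is onto.

The group $G$ is generated by $G_1$ and its centraliser, and the centraliser preserves $V_u$. Therefore $V=G_1{\cdot}V_u$. If $v\in V_u$ has a closed $G_1$-orbit, then $\lim_{t\to\infty}u(t){\cdot}v$ lies in that orbit and is fixed by $u$.
\end{proof}

\section{Necessity of the condition on inner weights}\label{sect:conv}

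\noindent
We first treat the case where $\rho$ is an interior point of $\sZ$. Let $F_\chi(q)$ be the Hilbert series of $M_\chi$, viewed as a rational function.

\begin{prop}\label{prop:recip}
Suppose that $G\ne1$ and $\eta(\lambda)>0$ for all $\lambda\ne0$. Put $n=\dim V$ and $k=n-\rk G$. Then $F_\chi(q^{-1})=(-1)^kq^nF_\chi(q)$ for every inner weight $\chi$.
\end{prop}
\begin{proof}
Let $h_\mu(q)$ be the Hilbert series of the $\mu$-weight space of $R$. By self-duality $h_\mu=h_{-\mu}$, and Weyl's formula gives
\[
 F_\chi=\sum_{w\in W}\operatorname{sgn}(w)\,h_{\chi+\rho-w\rho}.
\]
It suffices to prove the functional equation for each $h_\mu$ in this sum.

By \eqref{eq:supp}, $\rho$ is an interior point of $\sZ$, and $\chi+\rho\in\sZ$. Hence $\mu=\sum a_i\beta_i$ with all $|a_i|<1$. Let $\Phi:\BR^n\to\BE$ send the basis vectors to the weights of $V^*$. This map is onto, and it kills $\mathbf 1=(1,\dots,1)$. Since the weights come in opposite pairs, there is $c\in(-1,0)^n$ with $\Phi(c)=\mu$.

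Let $P=\BR^n_{\ge0}\cap\ker\Phi$, a pointed cone of dimension $k$. For $S\subset\BR^n$, put $\sigma_S(q)=\sum q^{x_1+\dots+x_n}$, summed over $x\in S\cap\BZ^n$. An integer vector satisfies $x\ge c$ if and only if $x\ge0$, and it satisfies $x\ge-c$ if and only if $x\ge\mathbf 1$. Therefore
\[
 \sigma_{c+P}=h_\mu,\qquad \sigma_{-c+P}=q^nh_{-\mu}=q^nh_\mu .
\]

Triangulate $P$ into rational simplicial cones $P_j$ of dimension $k$. Move $c$ slightly inside $\Phi^{-1}(\mu)$, so that no integer point lies on the translate by $\pm c$ of the span of a facet of any $P_j$. Then $\sigma_{\pm c+P}=\sum_j\sigma_{\pm c+P_j}$.

Let $y_1,\dots,y_k$ be integer generators of $P_j$, let $e_i$ be the coordinate sum of $y_i$, and put $\Pi=\sum_i(0,1)\,y_i$. Then $\sigma_{\pm c+P_j}=\sigma_{\pm c+\Pi}/\prod_i(1-q^{e_i})$. The map $x\mapsto\sum_i y_i-x$ exchanges the integer points of $c+\Pi$ and $-c+\Pi$. Hence $\sigma_{c+P_j}(q^{-1})=(-1)^k\sigma_{-c+P_j}(q)$. Summing over $j$ completes the proof.
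\end{proof}

In the remaining case we shall factor out a normal subgroup. The next lemma compares the functions $\eta$ before and after this step.

\begin{lm}\label{lm:lift}
In the setting of \ref{ss:factor}, let $\bar\lambda$ be a rational cocharacter of $\bar G$. There is a point $v\in V$ with closed $G_1$-orbit and a lift $\lambda$ of $\bar\lambda$ to $G$ with the following property. The lift $\lambda$ centralises $H_1=(G_1)_v$, and
\[
 \eta(\lambda+\nu)=\bar\eta(\bar\lambda)+\eta(\nu)
\]
for every rational cocharacter $\nu$ of $H_1$.
\end{lm}
\begin{proof}
We may assume that $\bar\lambda\ne0$, and we may replace $\bar\lambda$ by a positive multiple. Consider the points $v$ with closed $G_1$-orbit whose image $\bar v\in\bar V$ is fixed by $\bar\lambda$. Choose one for which $H_1$ has the smallest dimension and, subject to this, the fewest components.

Let $G'\subset G$ be the preimage of $\bar\lambda(\Gm)$. It preserves the unique closed $G_1$-orbit over $\bar v$. Hence $H=G'_v$ is reductive and maps onto $\bar\lambda(\Gm)$, with kernel $H_1$. Lift a multiple of $\bar\lambda$ to the centre of $H^0$, and average the lift over $H/H^0$. We obtain a lift $\lambda$ that is central in $H$.

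Let $N$ be an $H$-stable complement to $\g_1{\cdot}v$. Write $N=N^\lambda\oplus N''$, where $N''$ is the sum of the non-zero weight spaces of $\lambda$. Since $N=V-\g_1+\h_1$, the module $N$ is self-dual for $H_1\times\lambda(\Gm)$. The morphism $N\md H_1\to\bar V$ is $\lambda$-equivariant and \'etale at the origin. In particular, $\BC[N]^{H_1}$ is polynomial.

We claim that $H_1$ acts trivially on $N''$. Otherwise some weight space $N_j$ with $j\ne0$ contains a non-trivial simple $H_1$-module $U$, and $N_{-j}$ contains $U^*$. The pairing of $U$ with $U^*$ defines a quadratic invariant $Q$ of $\lambda$-weight zero that vanishes on $N^{H_1}$. It is not a polynomial in the linear invariants. So it can be included in a system of free homogeneous generators of $\BC[N]^{H_1}$ consisting of $\lambda$-weight vectors.

The line in $N\md H_1$ on which all the other generators vanish is fixed pointwise by $\lambda$. Its non-zero points are not in the image of $N^{H_1}$. Hence the closed orbits over them have stabilisers strictly smaller than $H_1$. By $\langle1\rangle$, this contradicts the choice of $v$, and the claim is proved.

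Thus $N\md H_1=(N^\lambda\md H_1)\times N''$. Comparing tangent spaces, we see that $\lambda$ has the same non-zero weights in $N''$ as in $\bar V$. Finally,
\[
 V-\g=(N''-\bar\g)+(N^\lambda-\h_1)
\]
as virtual $H$-modules. The cocharacter $\nu$ acts trivially on the first bracket, and $\lambda$ acts trivially on the second. The formula follows.
\end{proof}

\begin{prop}\label{prop:red}
Suppose that $\eta(\lambda)\le0$ for some $\lambda\ne0$. Then there is a connected closed normal subgroup $G_1\ne1$ such that
\begin{itemize}
\item[\sf (i)] $R^{G_1}$ is polynomial;
\item[\sf (ii)] every inner weight $\chi$ of $(G,V)$ is a weight of $\bar G$, and $\chi+\bar\rho\in\bar\sZ$.
\end{itemize}
\end{prop}
\begin{proof}
We first find a dominant rational $\xi\ne0$ such that
\begin{equation}\label{eq:xi}
 \tfrac12\eta(\xi)+d(0)|\xi|=0 .
\end{equation}
If $u_0\ne0$, take $\xi=u_0$ and use Lemma~\ref{lm:near}(i). If $u_0=0$, then $\eta\ge0$ everywhere, and $\eta(\lambda)=0$ for some dominant rational $\lambda\ne0$. If this $\lambda$ is central, take $\xi=\lambda$. If it is not, take $\xi=\lambda-w_0\lambda$, which satisfies $\eta(\xi)=0$ by convexity.

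Thus $\xi$ is either central or has no central component. By \eqref{eq:test} and \eqref{eq:xi}, every inner weight satisfies $(\chi,\xi)\le0$.

If $\xi$ is central, let $G_1$ be its image. Then $s_V(\xi)=\eta(\xi)=0$, so $G_1$ acts trivially on $V$. Inner weights are trivial on $G_1$, because $-\xi$ also satisfies \eqref{eq:xi}.

Otherwise, let $G_1$ be the product of the simple factors in which $\xi$ has a non-zero component. A dominant weight that is non-trivial on $G_1$ pairs positively with $\xi$. So inner weights are again trivial on $G_1$. Now pass from $G$ to $G_1$. This does not change $\eta(\xi)$. It replaces $\sZ$ and $\rho$ by their orthogonal projections, so it does not increase $d(0)$. Hence the inner weights of $(G_1,V)$ also satisfy $(\chi,\xi)\le0$, and they are all zero. Theorem~\ref{thm:suff} gives (i).

It remains to prove that $\chi+\bar\rho\in\bar\sZ$. Let $\bar\lambda$ be a rational cocharacter of $\bar G$, and let $b$ be its largest weight in $\sR(\chi)$. Take $v$ and $\lambda$ as in Lemma~\ref{lm:lift}. In all cases $G_1$ contains $u_0$. By Proposition~\ref{prop:u0}, the group $H_1$ therefore has a rational cocharacter $\nu$ conjugate to $u_0$. We have $|\nu|=d(0)$ and $\frac12\eta(\nu)=-|\nu|^2$. These equalities also hold for $-\nu$, so we may assume that $(\lambda,\nu)\le0$.

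Since $G_1$ acts trivially on $\sR(\chi)$, the largest weight of $\lambda+t\nu$ in $\sR(\chi)$ is $b$. For rational $t>0$, \eqref{eq:test} and Lemma~\ref{lm:lift} give
\[
 b\le\tfrac12\bar\eta(\bar\lambda)-t|\nu|^2+|\nu|\,|\lambda+t\nu| .
\]
As $t\to\infty$, the right-hand side tends to $\frac12\bar\eta(\bar\lambda)+(\lambda,\nu)$. Hence $b\le\frac12\bar\eta(\bar\lambda)$ for every $\bar\lambda$. By \eqref{eq:test} for $\bar V$, this means that $\chi+\bar\rho\in\bar\sZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Sufficiency is Theorem~\ref{thm:suff}. For the converse, let $A$ be polynomial and let $\chi\ne0$ be inner. We prove that $M_\chi=0$ by induction on $\dim G$.

Suppose that $\eta(\lambda)\le0$ for some $\lambda\ne0$, and apply Proposition~\ref{prop:red}. The $\bar G$-module $\bar V$ is self-dual, and it has the same $A$ and the same $M_\chi$. The weight $\chi$ is inner for $\bar V$, so the induction hypothesis applies.

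Otherwise Proposition~\ref{prop:recip} applies to both $\chi$ and $0$. Hence $g=F_\chi/F_0$ satisfies $g(q^{-1})=g(q)$. By the syzygy theorem, $g$ is a polynomial in $q$, so it is constant. Since $M_\chi$ has no elements of degree zero, $g(0)=0$. Thus $F_\chi=0$.
\end{proof}

\section{Groups generated by reflections}\label{sect:refl}

\noindent
Let $X^{(1)}$ be the union of the strata of codimension at most one. It is open in $X$. For orthogonal modules, facts like the next lemma go back to Schwarz \cite{S80}.

\begin{lm}\label{lm:div}
\begin{itemize}
\item[\sf (i)] The complement of $\pi^{-1}(X^{(1)})$ has codimension at least two in $V$.
\item[\sf (ii)] If $H$ is a reflection subgroup with slice $N$, then $\BC[N]^{H^0}=\BC[N]^H$.
\end{itemize}
\end{lm}
\begin{proof}
(i) By $\langle3\rangle$, it suffices to show the following: if the null-cone of a self-dual $H^0$-module $N'$ contains a hypersurface, then $\dim N'\md H^0\le1$. We may assume that there are non-constant invariants. Then the hypersurface is a component of the null-cone, defined by a homogeneous irreducible semi-invariant $p$ of some weight $\theta$. Every homogeneous invariant of positive degree is divisible by $p$. If $\theta=0$, it follows that $p$ generates the invariants.

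Suppose that $\theta\ne0$. Twisting $N'$ by a Chevalley involution of $H^0$ gives the dual module, which is isomorphic to $N'$. So this involution is induced by a linear automorphism of $N'$. The automorphism preserves the null-cone and takes $p$ to an irreducible semi-invariant $p'$ of weight $-\theta$. Every homogeneous invariant of positive degree is then divisible by the invariant $pp'$. Hence $pp'$ generates the invariants.

(ii) Let $H=G_v$. There is nothing to prove if $N'\md H$ is a point. Otherwise $\BC[N']^{H^0}$ is a normal graded algebra of dimension one, so it equals $\BC[f]$ with $f$ homogeneous. The group $H$ acts on $f$ through a character $\zeta$ of finite order $e$. Assume that $e>1$.

Let $D$ be the closure of the stratum of $\pi(v)$. On $N\md H$ it is defined by $f^e$. Hence the part of the pull-back of $D$ that dominates $D$ has the form $eE$, for an effective divisor $E$ on $V$. This divisor is stable under $G$ and under scalars. So $E$ is the divisor of a homogeneous semi-invariant $p$ of some weight $\theta$.

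The restriction of $p$ to $v+N$ is $f$ times a function that does not vanish at $v$. Since $H$ fixes $v$, we get $\theta|_H=\zeta$. By self-duality, there is a non-zero semi-invariant $p'$ of weight $-\theta$ and of the same degree as $p$. Its restriction to $v+N$ is $H^0$-invariant and has weight $\zeta^{-1}\ne1$. It is therefore divisible by $f$.

Every component of $E$ is $G$-stable and maps onto $D$, so it contains $v$. It follows that $p$ divides $p'$. The degrees are equal, so $\theta=-\theta$. As $G$ is connected, $\theta=0$. This contradicts $e>1$.
\end{proof}

\begin{lm}\label{lm:proj}
Let $U$ be a $G$-module. Suppose that for every reflection subgroup $H$, with slice $N$, no non-trivial simple $H^0$-submodule of $U$ occurs in $\BC[N]$. Then $U^H$ is a $G$-submodule that does not depend on $H$. Its dimension is the rank of $\Mor_G(V,U)$.
\end{lm}
\begin{proof}
Since $N$ is self-dual, the hypothesis also holds for $U^*$. Together with Lemma~\ref{lm:div}(ii), it gives
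\[
 \Mor_H(N,U)=\BC[N]^H\otimes U^H,\qquad \Mor_H(N,U^*)=\BC[N]^H\otimes (U^*)^H .
\]
By $\langle2\rangle$, the modules $\Mor_G(V,U)$ and $\Mor_G(V,U^*)$ are locally free of rank $\dim U^H$ over $X^{(1)}$, and their natural pairing is perfect there.

If $\{\phi_i\}$ and $\{\psi_i\}$ are local dual bases, the tensor $\sum\phi_i\otimes\psi_i$ does not depend on their choice. It therefore defines a $G$-equivariant morphism
\[
 \pi^{-1}(X^{(1)})\to U\otimes U^*=\operatorname{End}(U),
\]
which is homogeneous of degree zero. At a point $v$ with closed orbit, its value is the $G_v$-equivariant projector onto $U^{G_v}$. By Lemma~\ref{lm:div}(i), the morphism extends to $V$. Having degree zero, it is constant.
\end{proof}

\begin{prop}\label{prop:triv}
If $\chi$ is inner and $M_\chi\ne0$, then all reflections act trivially on $\sR(\chi)$.
\end{prop}
\begin{proof}
We may assume that $\chi+\rho\in\sZ$. Indeed, if $d(0)>0$, then $\eta(u_0)<0$. We can then pass to $(\bar G,\bar V)$ by Proposition~\ref{prop:red}, and reflections are mapped to reflections by \ref{ss:factor}.

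Let $H$ be a reflection subgroup with slice $N$. By \eqref{eq:slice}, the functions $\eta$ of $(G,V)$ and of $(H^0,N)$ agree on the cocharacters of $H^0$. Apply \eqref{eq:test} with $c=0$ to both pairs. It shows that the highest weight of every simple $H^0$-submodule of $\sR(\chi)$ is inner for $(H^0,N)$.

The $H^0$-module $N$ is self-dual. It is also coregular, because $N\md H^0=N^H\times N'\md H^0$ and the second factor is a normal cone of dimension at most one. By Theorem~\ref{thm:B} for $(H^0,N)$, the module $U=\sR(\chi)$ satisfies the hypothesis of Lemma~\ref{lm:proj}. So $\sR(\chi)^H$ is a $G$-submodule, and it is non-zero because $M_\chi\ne0$. Hence $\sR(\chi)^H=\sR(\chi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $G=G_r$, then $V$ is coregular by Proposition~\ref{prop:triv} and Theorem~\ref{thm:suff}.

(i) Let $G_c$ be the subgroup generated by the identity components of the reflection subgroups. It is closed, connected and normal. Let $H=G_v$ be a reflection subgroup with slice $N$. The orbit $G_c{\cdot}v$ is closed. Its stabiliser $H\cap G_c$ contains $H^0$, and its slice is the sum of $N$ and the trivial module $\g/\g_c$. So $H\cap G_c$ is a reflection subgroup for $(G_c,V)$. Thus $G_c$ is generated by its own reflections, and $R^{G_c}$ is polynomial.

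Put $\bar V=V\md G_c$ and $\bar G=G/G_c$. By \ref{ss:factor}, all reflection subgroups $\bar H$ of $\bar G$ are finite. So the hypothesis of Lemma~\ref{lm:proj} holds for every $\bar G$-module. In particular, $\bar V^{\bar H}$ is a submodule of $\bar V$ that does not depend on $\bar H$.

For the open stratum, $N'/\bar H$ is a point, and hence $N'=0$. A general vector of $\bar V$ therefore has a closed orbit, and it is fixed by a reflection subgroup. It follows that $\bar V^{\bar H}=\bar V$. So every reflection subgroup of $\bar G$ equals the kernel of the action on $\bar V$. This kernel is $G_r/G_c$. Hence $V\md G_r=\bar V$, and $G/G_r$ has no non-trivial reflections.

(ii) Let $V$ be orthogonal and coregular. We must show that $G=G_r$. By (i) and \ref{ss:factor}, we may replace $(G,V)$ by $(G/G_r,V\md G_r)$. So we may assume that all reflection subgroups are trivial, and we must show that $G=1$.

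Now $\pi$ is a principal bundle over $X^{(1)}$, and $Y=X\setminus X^{(1)}$ has codimension at least two. Suppose that $G\ne1$. Let $K$ be a maximal compact subgroup, and let $E$ be a $K$-stable real form of $V$ with an invariant Euclidean norm. Since $G$ acts faithfully, $E\ne E^K$. Let $f_1$ be the squared length of the component orthogonal to $E^K$. It is not a polynomial in the linear invariants. So it can be completed to a system $f_1,\dots,f_l$ of free generators of $A$ that are real on $E$. These identify $X$ with $\BC^l$.

The map $f=(f_1,\dots,f_l):E\to\BR^l$ is proper, because the squared norm is a polynomial in the $f_i$. It is a submersion over $\BR^l\setminus Y$, and its image meets this set since $E$ is Zariski dense in $V$. The set $\BR^l\setminus Y$ is connected and dense in $\BR^l$. Hence $f$ is onto. This is impossible, since $f_1\ge0$.
\end{proof}

\section{Applications: compact groups, adjoint vector fields and examples}\label{sect:appl}

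\noindent
Let a compact connected Lie group $K$ act orthogonally on a Euclidean space $E$. For $v\in E$, let $N'_v$ be the orthogonal complement of the $K_v$-fixed vectors in the normal space to the orbit. The orbit is principal if $N'_v=0$. It lies on a boundary face of $E/K$ if $N'_v\ne0$ and $K_v$ is transitive on the unit sphere of $N'_v$.

\begin{cl}
The algebra $\BR[E]^K$ is polynomial if and only if $K$ is generated by the stabilisers of the points whose orbits are principal or lie on boundary faces. If $K$ is simple and acts non-trivially, this happens if and only if $E/K$ has a boundary face.
\end{cl}
\begin{proof}
Put $G=K_\BC$ and $V=E\otimes\BC$. Up to conjugacy, the stabilisers of closed $G$-orbits and their slices are the complexifications of those for $K$, see \cite[\S\,5]{S80}. So the groups in the statement correspond to the reflection subgroups. If they generate $K$, then $G=G_r$.

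Conversely, suppose that $G=G_r$. The proof of Theorem~\ref{thm:A}(i) shows that $G_r/G_c$ is finite, so $G=G_c$. The Lie algebras of the stabilisers in question then span that of $K$, and these stabilisers generate $K$. The first assertion now follows from Theorem~\ref{thm:A}(ii).

Let $K$ be simple. The stabiliser at a boundary face strictly contains a principal one, so it acts non-trivially on $E$. By Lemma~\ref{lm:div}(ii), it has positive dimension. Its conjugates therefore generate $K$. If there is no boundary face, the last paragraph of the proof of Theorem~\ref{thm:A} shows that $V$ is not coregular. That paragraph uses only that $E\ne E^K$ and that $\pi$ is smooth at the real points over the complement of a subset of codimension at least two.
\end{proof}

Following \cite{Pa}, call the vector fields on $V$ coming from $\g$ the \emph{adjoint vector fields}. They are linearly dependent over $\BC[V]$ exactly when the stabiliser of a general point has positive dimension.

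\begin{cl}
Let $G$ be semisimple and $V$ self-dual. Suppose that the stabiliser of a general point has a non-trivial image in each simple factor of the adjoint group. Then $V$ is coregular. In particular, if $G$ is simple and the adjoint vector fields are linearly dependent over $\BC[V]$, then $V$ is coregular.
\end{cl}
\begin{proof}
By the slice theorem, the stabiliser of a general point lies in the stabiliser of a closed orbit over the open stratum, and hence in $G_r$. A normal subgroup with a non-trivial image in each adjoint simple factor is the whole of $G$.
\end{proof}

\noindent
So for such modules the first hypothesis of \cite[Theorems 4.2 and 4.9]{Pa} is automatic. For an arbitrary self-dual module, Theorem~\ref{thm:A} provides a canonical linear model of $V\md G$ on which the theorems of Dixmier and of Levasseur and Stafford hold.

\begin{cl}
Let $V$ be self-dual, and put $\bar V=V\md G_r$ and $\bar G=G/G_r$. The centraliser of $\BC[\bar V]^{\bar G}=\BC[V]^G$ in the algebra of differential operators on $\bar V$ is $\BC[\bar V]\otimes U(\bar\g)$. In particular, every vector field on $\bar V$ that kills the invariants is a $\BC[\bar V]$-linear combination of adjoint vector fields.
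\end{cl}
\begin{proof}
Over $X^{(1)}$, the quotient map of $\bar V$ is a principal $\bar G$-bundle. On its total space, the operators that commute with the invariants are the relative differential operators. They form a free module over the functions, with a Poincar\'e--Birkhoff--Witt basis of $U(\bar\g)$ as a basis. By Lemma~\ref{lm:div}(i), the coefficients of such an operator extend to $\bar V$.
\end{proof}

When the action is generically free with closed general orbits, Theorem~\ref{thm:B} involves nothing but lattice points.

\begin{cl}
Suppose that a self-dual module $V$ has a closed orbit with trivial stabiliser. Then $V$ is coregular if and only if $0$ is the only dominant weight $\chi$ with $\chi+\rho\in\sZ$.
\end{cl}
\begin{proof}
Proposition~\ref{prop:u0} gives $u_0=0$, so $\rho\in\sZ$. Every simple module occurs in $\BC[G]$, and hence in $\BC[V]$.
\end{proof}

\begin{ex}
Let $G=Sp_{2r}$ act on $k$ copies of $\BC^{2r}$. Here $\sZ=[-k/2,k/2]^r$ and $\rho=(r,\dots,1)$. There is a non-zero inner weight if and only if $r+1\le k/2$. In that case $(1,0,\dots,0)$ is inner, and it occurs in $\BC[V]$. So $V$ is coregular exactly for $k\le2r+1$. In the same way, $k$ copies of the standard module of $SO_n$, with $n\ge5$, form a coregular module exactly for $k\le n-1$. These are the thresholds given by the second fundamental theorems.
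\end{ex}

\begin{ex}
Let $G=SL_2$, and let $s$ be the sum of the positive weights of $V$. A weight $\chi\ge1$ is inner if and only if $2\chi+2\le s$. For binary cubics $s=4$, and the inner weight $1$ does not occur in $\BC[V]$. For quartics $s=6$, and the inner weights $1$ and $2$ do not occur. Both modules are therefore coregular. For three binary quadratics we also have $s=6$, but now the weight $2$ occurs, and the module is not coregular.
\end{ex}

\section{Some open questions}\label{sect:open}

\noindent
Two of our hypotheses cannot simply be dropped. The symplectic $SL_2$-module $3\BC^2$ is coregular and has no non-trivial reflections. So Theorem~\ref{thm:A}(ii) needs orthogonality.

For a module that is not self-dual, the natural substitute for $\sZ$ is the sum of the segments $[0,\beta/2]$ over all weights $\beta$. For $SL_3$ acting on $5\BC^3$, this polytope contains $\rho$, and $\eta=1$ on the highest coroot. Hence $0$ is the only inner weight. Yet the quotient is the cone over the Grassmannian of $3$-planes in $\BC^5$, which is singular. So Theorem~\ref{thm:B} needs self-duality.

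We have neither a proof nor a counterexample for the following two statements.

\begin{qtn}
Is $\BC[V]^{G_r}$ polynomial for every module $V$ of a connected reductive group?
\end{qtn}

\begin{qtn}
Does Theorem~\ref{thm:A}(ii) hold for disconnected reductive groups?
\end{qtn}

\noindent
In the second question, the difficult case is that of a group generated by reflections whose identity component is not. A basic example is $O_n$ acting on $n$ vectors.

\end{document}
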